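\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newcommand{\sub}{\subseteq}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\diag}{diag}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{A direct proof of decoupling for all smooth hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of $\ell^p$ decoupling into flat parallelograms for all smooth hypersurfaces in all dimensions, with uniform constants for graphs and sublevel sets of polynomials of bounded degree. Li and Yang proved this for hypersurfaces in $\R^4$, and in higher dimensions under a hypothesis on polynomials with vanishing Hessian determinant. We need no such hypothesis. The proof uses only the Bourgain--Demeter inequality for quadratic forms and basic properties of semialgebraic sets.
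\end{abstract}

\maketitle

\section{Introduction}

Decoupling originates in Wolff's work on the cone \cite{Wolff}. Bourgain and Demeter \cite{BD15,BD17} found the sharp inequalities for hypersurfaces whose Gaussian curvature never vanishes. Once the curvature may vanish, the flat pieces no longer have a common shape, and finding suitable pieces becomes part of the problem.

This has been done for plane curves \cite{Yang}, for special classes of surfaces \cite{BDK,Kemp}, and for all smooth surfaces in $\R^3$ \cite{LY21,GMO}. The work closest to ours is that of Li and Yang \cite{LY25}. They conjectured uniform decoupling for graphs and sublevel sets of polynomials in every dimension, and proved it under the hypothesis that it holds for graphs with $\det D^2\phi\equiv0$. Their argument combines the degeneracy locating principle of \cite{LY24} with an induction on the degree. The classification of such $\phi$ in three variables \cite{dBE} then gave an unconditional theorem in $\R^4$, and the methods of \cite{LYrad} covered homogeneous polynomials in four variables.

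We prove the whole conjecture without any of these tools. In particular we never have to understand the set where the curvature degenerates, or the polynomials for which it vanishes identically.

\subsection{Formulation of decoupling}
Put $p_k=2(k+2)/k$, with $p_0=\infty$, and $\alpha=\frac12-\frac1p$. Our conventions on parallelograms are in Section \ref{sec:notation}.

\begin{defn}
A finite family $\cR$ of parallelograms \emph{decouples} in $L^p$ at cost $D$ if
\begin{equation}\label{eq:dec}
\Big\|\sum_{R\in\cR}f_R\Big\|_p\le D\,(\#\cR)^{\alpha}\Big(\sum_{R\in\cR}\|f_R\|_p^p\Big)^{1/p}
\end{equation}
whenever each $f_R$ is a Schwartz function with Fourier support in $R$.
\end{defn}

For a function $a$ on a set $\Omega$, write $N^a_h(\Omega)=\{(x,t):x\in\Omega,\ |t-a(x)|\le h\}$.

\begin{defn}
The family $\cR$ \emph{decouples the graph of $a$ at scale $h$}, at cost $\lesssim D$, if there are affine functions $\ell_R$ with $|a-\ell_R|\lesssim h$ on $R$ such that, for every $r\ge1$, the parallelograms $rN^{\ell_R}_h(R)$ decouple at cost $\lesssim_r D$.
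\end{defn}

Any parallelograms equivalent to the sets $N^a_h(R)$ then decouple, which is the formulation used in \cite{LY25}. The one result from harmonic analysis that we quote is the following.

\begin{thm}[Bourgain--Demeter]\label{thm:BD}
Let $k\ge1$, $|c_1|,\dots,|c_k|\sim1$ and $0<\tau\le1$. Let $u_\nu\in\R^k$ be points with $|u_\nu|\lesssim1$, with $O(1)$ of them in each ball of radius $\tau^{1/2}$. Suppose that $f_\nu$ has Fourier support in
\[
\Big\{(u,s)\in\R^k\times\R:\ |u-u_\nu|\lesssim\tau^{1/2},\ \Big|s-\sum_ic_iu_i^2\Big|\lesssim\tau\Big\}.
\]
Then for $2\le p\le p_k$ and $\eps>0$,
\[
\Big\|\sum_\nu f_\nu\Big\|_p\lesssim_\eps\tau^{-\eps-k\alpha/2}\Big(\sum_\nu\|f_\nu\|_p^p\Big)^{1/p}.
\]
\end{thm}

This is \cite[Theorem 1.1]{BD17}, in the subcritical form recorded in Section 2.1 there, after rescaling to $c_i=\pm1$ and splitting into $O(1)$ well separated subfamilies.

\subsection{Decoupling for polynomials}
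Let $\mathcal P_{n,d}$ be the set of polynomials in $n$ variables of degree at most $d$ that are bounded by $1$ on $[-1,1]^n$. We keep the names that \cite{LY25} gives to the following two statements. In both, $d\geq1$, $\phi\in\mathcal P_{n,d}$, $0<\delta\ll_{n,d}1$ and $0<\eps\le1$ are arbitrary. The constants depend only on $n,d,\eps,p$, and the cover does not depend on $p$.

\begin{defn}[$U(n)$]
The cube $[-1,1]^n$ has a boundedly overlapping cover by $(\phi,\delta)$-flat parallelograms in $[-2,2]^n$, of width at least $\delta$, which decouples the graph of $\phi$ at scale $\delta$ at cost $\lesssim\delta^{-\eps}$ for $2\le p\le p_n$.
\end{defn}

\begin{defn}[$S(n)$]
The set $\{x\in[-1,1]^n:|\phi(x)|\le\delta\}$ has a boundedly overlapping cover by parallelograms in $[-2,2]^n$, of width at least $\delta$ and on which $|\phi|\lesssim\delta$, which decouples at cost $\lesssim\delta^{-\eps}$ for $2\le p\le p_{n-1}$.
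\end{defn}

The restrictions of $U(n)$ to $\phi$ with $\det D^2\phi\equiv0$ and to homogeneous $\phi$ are called $Z(n)$ and $H(n)$.

\subsection{Main results}

\begin{thm}\label{thm:main}
The statements $U(n)$ and $S(n)$, and hence $Z(n)$ and $H(n)$, hold for every $n\ge1$. Moreover, $Z(n)$ holds in the larger range $2\le p\le p_{n-1}$.
\end{thm}

This is Conjecture 1.7 of \cite{LY25}. It contains the conditional theorem of that paper (Corollary 1.13), as well as its unconditional results $U(3)$, $S(4)$, $H(4)$, and $Z(3)$ for $2\le p\le4$. The auxiliary inequalities proved there for special polynomials are neither used nor reproved here.

\begin{cor}\label{cor:smooth}
The conclusions of $U(n)$ and $S(n)$ hold for every smooth function $\phi$ on $[-2,2]^n$ and all $\delta\ll_\phi1$. The constants depend only on $n,\eps,p$ and $\|\phi\|_{C^N}$, where $N=N(n,\eps)$.
\end{cor}

Both $U(n)$ and $S(n)$ come from one theorem, in which the domain is an arbitrary semialgebraic set. This freedom is what makes the induction short.

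\begin{thm}\label{thm:semi}
Let $0<\delta\le\eta\le1$ and $h,\eps>0$. Let $X\sub[-1,1]^n$ be semialgebraic and put $X^*=X+[-2\eta,2\eta]^n$. Let $a$ be a $C^3$ semialgebraic function on a convex open set containing $X^*$, with $|\nabla a|\le h/\eta$.

Then $X$ has a boundedly overlapping cover by parallelograms in $X^*$, of width at least $\delta^\eps\eta$, which decouples the graph of $a$ at scale $h$ at cost $\lesssim\delta^{-\eps}$ for $2\le p\le p_n$. If $\det D^2a\equiv0$, the range is $2\le p\le p_{n-1}$. The constants depend only on $n,\eps,p$ and the complexity of $X$ and $a$.
\end{thm}

\subsection{Outline of the paper}
After the preliminaries of Section \ref{sec:fields}, the proof has three steps.
\begin{enumerate}
\item At most points, the eigenvalues and eigenvectors of a semialgebraic Hessian $D^2a$ vary slowly. The symmetry of $D^3a$ then shows that the graph is close to a quadratic one at every scale, whatever the rank of $D^2a$. So Theorem \ref{thm:BD} decouples most of the graph (Section \ref{sec:graph}).
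\item A semialgebraic set is a union of bands around graphs. So induction on the dimension decouples most of the set (Section \ref{sec:most}).
\item What is left is again semialgebraic, and it is smaller by a factor $\delta^\eps$. We start afresh on it, and after $O(1/\eps)$ rounds nothing is left (Section \ref{sec:all}).
\end{enumerate}
Section \ref{sec:poly} deduces Theorem \ref{thm:main} and Corollary \ref{cor:smooth}. The factor $\#\cR$ in \eqref{eq:dec} behaves badly under iteration, since different pieces may split into different numbers of smaller ones. We therefore weight the pieces by their volumes until the third step.

Several ingredients are borrowed. The iteration over scales is that of Pramanik and Seeger \cite{PS}; see also \cite{BD15}. Decoupling a thin algebraic set by means of graphs appears in \cite{GZ,LY21,LY25}, and the reduction from smooth functions to polynomials is from \cite{LY21}. Li \cite{Li} keeps track of the sizes of the pieces in $\R^3$. Our fields of ellipsoids are slowly varying metrics in the sense of H\"ormander \cite[\S1.4]{Hor}. Lemma \ref{lem:key} resembles the self-concordance of \cite{NN}, and it is a quantitative relative of the fact that the kernel of a Hessian of constant rank is tangent to a foliation by affine subspaces \cite{CL}. Derivative bounds off a small set are standard in semialgebraic parametrisation \cite{Yom,PW}.

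\subsection{Notation}\label{sec:notation}
A parallelogram is a set $R=c+A[-1,1]^n$ with $A$ invertible, and $rR$ is its concentric dilate. It has \emph{width} at least $w$ if it contains the ball of radius $w$ about $c$. It is \emph{$(\phi,\delta)$-flat} if $|\phi(y)-\phi(x)-\nabla\phi(x)(y-x)|\le\delta$ for all $x,y\in R$. A family is \emph{boundedly overlapping} if $\sum_R1_{rR}\lesssim_r1$ for every $r\ge1$.

Gradients are row vectors, and $\|\cdot\|$ is the operator norm. For invertible matrices, $A\sim A'$ means $\|A^{-1}A'\|+\|A'^{-1}A\|\lesssim1$. The projection $\pi_j$ forgets the $j$th coordinate, and the one point of $\R^0$ has measure $1$.

We use three elementary facts freely. Decoupling inequalities are invariant under affine changes of the frequency variable. By Fubini's theorem, they persist when all Fourier supports are multiplied by $\R^m$. Finally, a union of $M$ families that decouple at cost $D$ decouples at cost $MD$.

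\section{Fields of ellipsoids}\label{sec:fields}

\noindent\fbox{Notation} In Sections \ref{sec:fields}--\ref{sec:all}, $\eps>0$ is small, $0<\delta\le\eta\le1$, and
\[
K=\delta^{-\eps}.
\]
Implicit constants and $C$ may depend on $n,\eps,p$ and the complexity of the data. We write $x\lessapprox y$ for $x\lesssim K^{C_n}y$, where $C_n$ depends on $n$ alone. We assume that $\delta$ is small in terms of $n,\eps$ and the complexity. In statements involving a dilation factor $r\ge1$, the constants and the smallness of $\delta$ may also depend on $r$. No construction depends on $p$ or $r$.

\subsection{Semialgebraic sets}
A set is \emph{semialgebraic of complexity at most $D$} if it is a Boolean combination of at most $D$ sets $\{P>0\}$ with $\deg P\le D$. A map is semialgebraic if its graph is. The coefficients are unrestricted, so using $\delta,\eta,h,K$ in a definition does not affect the complexity. From now on, semialgebraic means semialgebraic of complexity $O(1)$. We need the following standard facts \cite{BCR,vdD}.
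\begin{enumerate}
\item[(A1)] A set defined from semialgebraic sets by a first order formula of bounded length is semialgebraic. A point can be chosen semialgebraically in each nonempty fibre of a semialgebraic set.
\item[(A2)] A semialgebraic map is $C^3$ on an open semialgebraic subset of its domain of full measure.
\item[(A3)] A semialgebraic subset of $\R$ is a union of $O(1)$ points and intervals.
\end{enumerate}
By (A1), all the sets and maps that we go on to define by formulas are semialgebraic.

\begin{lem}\label{lem:semi}
\textup{(a)} If $F$, or $e^F$, is a $C^1$ semialgebraic function on an open set $J\sub\R$, then $\int_J|F'|\lesssim|F(J)|$.

\textup{(b)} If $W\sub\R^n$ is semialgebraic and $\kappa>0$, then
\[
\big|\{x\in W\cap[-1,1]^n:\ x+[-\kappa,\kappa]^n\not\sub W\}\big|\lesssim\kappa.
\]
\end{lem}

\begin{proof}
For (a), note that $J$ splits into $O(1)$ intervals on which $F$ is monotone, by (A3). For (b), which is a weak form of a theorem of Wongkew \cite{Won}, let $W_0=W$ and $W_j=\{x:x+[-\kappa,\kappa]e_j\sub W_{j-1}\}$. By (A3), $W_{j-1}\setminus W_j$ meets each line parallel to $e_j$ in measure $\lesssim\kappa$. The set in question is $(W_0\setminus W_n)\cap[-1,1]^n$, so Fubini's theorem finishes the proof.
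\end{proof}

\subsection{Fields}
For a matrix-valued function $A$, write $B_A(y,r)=\{y+A(y)u:|u|\le r\}$.

\begin{defn}
A \emph{field} on a bounded set $Y\sub\R^n$ is a semialgebraic map $A:Y\to GL_n(\R)$ such that $\|A^{-1}\|\lessapprox\eta^{-1}$ and, for every $r\ge1$,
\begin{equation}\label{eq:slow}
A(y)\sim A(z)\quad\text{whenever}\quad B_A(y,r)\cap B_A(z,r)\ne\varnothing .
\end{equation}
It is \emph{inscribed} in $X$ if $B_A(y,K)\sub X$ for all $y\in Y$. A set $\cN\sub Y$ is \emph{$A$-separated} if the ellipsoids $B_A(y,1)$, $y\in\cN$, are disjoint. The field \emph{has budget $V$} in $L^p$ if, for every $r\geq1$ and every $A$-separated $\cN$,
\begin{equation}\label{eq:budget}
\Big\|\sum_{y\in\cN}f_y\Big\|_p\lessapprox\bigg\|\Big(\frac{V}{|\det A(y)|}\Big)^{\alpha}\|f_y\|_p\bigg\|_{\ell^p(y\in\cN)}
\end{equation}
whenever $f_y$ has Fourier support in $B_A(y,r)$.
\end{defn}

These properties pass to semialgebraic subsets of $Y$. Separated sets have $\lesssim\delta^{-C}$ points.

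Let $\cN$ be a maximal $A$-separated subset of a set $\mathcal M\sub Y$. For each $z\in\mathcal M$ we can choose a \emph{parent} $y\in\cN$ such that $B_A(y,1)$ meets $B_A(z,1)$. By \eqref{eq:slow},
\begin{equation}\label{eq:parent}
A(z)\sim A(y),\qquad B_A(z,r)\sub B_A(y,Cr),\qquad \sum_{y\in\cN}1_{B_A(y,r)}\lesssim_r1,
\end{equation}
where the last bound follows by comparing volumes.

\begin{lem}\label{lem:field}
Let $A$ be a field on $Y$.

\textup{(a)} If $A$ has budget $V$ and $\Theta$ is a semialgebraic map from $Y$ to the orthogonal matrices, then $K^{-4}A\Theta$ is a field with budget $V$.

\textup{(b)} If $W$ is semialgebraic and $\kappa>0$, then
\[
\big|\{y\in Y\cap W:B_A(y,\kappa)\not\sub W\}\big|\lesssim\kappa\,\Big|\bigcup_{y\in Y}B_A(y,1)\Big|.
\]
\end{lem}

\begin{proof}
(a) The field conditions are clear. Given a $K^{-4}A\Theta$-separated set, choose parents with respect to $A$. Each parent has $\lesssim K^{4n}$ children. Apply \eqref{eq:budget} to the sums over children, and then use the triangle inequality.

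(b) Choose parents for all points of $Y$. Apply Lemma \ref{lem:semi}(b) in coordinates in which $B_A(y,C)$ is the unit ball. It shows that the children of $y$ contribute measure $\lesssim\kappa|B_A(y,1)|$. Now sum over the parents $y$.
\end{proof}

\section{Decoupling most of a graph}\label{sec:graph}

\begin{prop}\label{prop:graph}
Let $X\sub[-2,2]^n$ with $|X|\le V$, and let $A$ be a field on $Y$ that is inscribed in $X$. Let $h>0$, and let $a$ be a $C^3$ semialgebraic function on an open set containing $X$, with $|\nabla a|\le Kh/\eta$ on $Y$. Then there are $Y'\sub Y$ with $|Y\setminus Y'|\lesssim V/K$ and a field $G$ on $Y'$, inscribed in $X$, with the following properties.
\begin{enumerate}
\item[(i)] $\|G(y)^TD^2a(x)G(y)\|\lesssim h$ for $x\in B_G(y,K)$.
\item[(ii)] Suppose that $A$ has budget $V$ in $L^p$, where $2\le p\le p_n$. Then \eqref{eq:budget} holds with $G$ in place of $A$, for functions $f_y$ on $\R^{n+1}$ with Fourier support in $N^a_{rh}(B_G(y,r))$. If $\det D^2a\equiv0$, we may allow $2\le p\le p_{n-1}$.
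\end{enumerate}
\end{prop}

The proof occupies this section.

\subsection{Removing a small set}
By (A1), choose orthogonal matrices $\Theta(x)$ such that $E=K^{-4}A\Theta$ satisfies
\begin{equation}\label{eq:diag}
E^T(D^2a)E=\diag(\lambda_1,\dots,\lambda_n)\quad\text{on }Y.
\end{equation}
Since $A$ is inscribed in $X$, we have $\|E\|\le1$. Put $\mu_i=h+|\lambda_i|$. Let $E_k$ be the $k$th column of $E$, and let $\partial_k$ denote differentiation along $E_k$. We claim that, outside a set of measure $\lesssim V/K$, the functions $E$ and $\mu_i$ are $C^1$ and
\begin{equation}\label{eq:generic}
\|(D^2a)E\|\le h/\eta,\qquad\|E^{-1}\partial_kE\|\le K^{-2},\qquad|\partial_k\mu_i|\le K^{-2}\mu_i .
\end{equation}

To see this, cover $Y$ by the sets $Y\cap B_A(y,C)$, where $y$ runs over a maximal $A$-separated set. Their ellipsoids have total volume $\lesssim V$. On one of them use the coordinates $x=y+A(y)u$, in which $E_k$ has length $\lesssim K^{-4}$. Suppose that $F$ or $e^F$ is semialgebraic on a subset of $Y\cap B_A(y,C)$, and that $|F|\lesssim M$. Then (A2) and Lemma \ref{lem:semi}(a) give $\int|\nabla_uF|\,du\lesssim M$. Hence
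\[
|\partial_kF|\le K^{-3}M\quad\text{outside a set of $u$-measure }O(1/K).
\]
The entries of $\nabla a$, with $M=Kh/\eta$, give the first bound in \eqref{eq:generic}. The entries of $A(y)^{-1}A\Theta\sim\Id$, with $M=1$, give the second. Where the first bound holds we have
\begin{equation}\label{eq:range}
1\le\mu_i/h\le2/\delta .
\end{equation}
So there we may take $F=\log(\mu_i/h)$ and $M=K$, which gives the third.

Let $W\sub Y$ be the largest open set on which $E$ and $\mu_i$ are $C^1$ and \eqref{eq:generic} holds. Put
\[
Y'=\{y\in W:B_E(y,K)\sub W\}.
\]
Since $B_E(y,K)=B_A(y,K^{-3})$, Lemma \ref{lem:field}(b) gives $|Y\setminus Y'|\lesssim V/K$.

\subsection{Flat ellipsoids vary slowly}
For a scale $\sigma\ge h$, define
\[
m_i=1+|\lambda_i|/\sigma,\qquad G^\sigma=E\diag(m_1^{-1/2},\dots,m_n^{-1/2}).
\]

\begin{lem}\label{lem:key}
Let $y\in Y'$ and $x\in B_{G^\sigma}(y,K)$. Then
\[
\|G^\sigma(y)^{-1}G^\sigma(x)-\Id\|\lesssim K^{-1},
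\]
and $|D^3a(x)(w,w,w)|\lesssim K^{-2}\sigma\,|G^\sigma(y)^{-1}w|^3$ for all $w\in\R^n$.
\end{lem}

\begin{proof}
On $W$ write $\partial_kE_j=\sum_i\Gamma_{ijk}E_i$ and $a_{ijk}=D^3a(E_i,E_j,E_k)$. By \eqref{eq:generic},
\[
|\Gamma_{ijk}|\le K^{-2},\qquad|\partial_k\lambda_i|\le K^{-2}\sigma m_i,\qquad|\partial_k\log m_i|\le K^{-2}.
\]
Differentiating \eqref{eq:diag} gives
\begin{equation}\label{eq:structure}
a_{ijk}+\lambda_j\Gamma_{jik}+\lambda_i\Gamma_{ijk}=1_{i=j}\,\partial_k\lambda_i .
\end{equation}
Thus $|a_{ijk}|\lesssim K^{-2}\sigma(m_i+m_j)$. Since $a_{ijk}$ is symmetric, we may use any two of the three indices on the right. Using the two with the smallest $m$, and recalling that every $m_i\ge1$, we get
\begin{equation}\label{eq:third}
|a_{ijk}|\lesssim K^{-2}\sigma(m_im_jm_k)^{1/2}.
\end{equation}
Using $j$ and $k$ instead and returning to \eqref{eq:structure}, we get $m_i|\Gamma_{ijk}|\lesssim K^{-2}(m_j+m_k)$. Also $m_i|\Gamma_{ijk}|\le K^{-2}m_i$. The geometric mean of these two bounds gives
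\begin{equation}\label{eq:gamma}
m_i|\Gamma_{ijk}|\lesssim K^{-2}(m_im_jm_k)^{1/2}.
\end{equation}

Abbreviate $G=G^\sigma$, with columns $G_j=m_j^{-1/2}E_j$. The derivative of $G_j$ along $G_k$ is
\[
\sum_i\frac{m_i\Gamma_{ijk}}{(m_im_jm_k)^{1/2}}\,G_i-\frac{\partial_k\log m_j}{2m_k^{1/2}}\,G_j .
\]
By \eqref{eq:gamma} all the coefficients are $O(K^{-2})$. So the derivative of $G$ along any vector $w$ satisfies $\|G^{-1}\nabla_wG\|\lesssim K^{-2}|G^{-1}w|$.

The segment from $y$ to $x$ lies in $B_E(y,K)\sub W$. Along it, $M(t)=G(y)^{-1}G(y+t(x-y))$ therefore satisfies
\[
M(0)=\Id,\qquad\|M'\|\lesssim K^{-1}\|M\|\,\|M^{-1}\|.
\]
As $K$ is large, continuity gives $\|M(1)-\Id\|\lesssim K^{-1}$. This is the first assertion. The second follows from it and \eqref{eq:third}.
\end{proof}

By Lemma \ref{lem:key}, $G^\sigma$ satisfies \eqref{eq:slow} on $Y'$. Since $\diag(\lambda_i)E^{-1}=E^TD^2a$, \eqref{eq:generic} gives
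\[
\|(G^\sigma)^{-1}\|\le\|E^{-1}\|+h^{-1}\|E^TD^2a\|\lessapprox\eta^{-1}.
\]
So each $G^\sigma$ is a field on $Y'$, inscribed in $X$. We take $G=G^h$. The matrix $G^T(D^2a)G=\diag(\lambda_i/m_i)$ has norm at most $h$, so (i) follows from Lemma \ref{lem:key}.

\subsection{Induction on scales}
It remains to prove (ii). Given a $G$-separated set, choose parents with respect to $E$. By Lemma \ref{lem:field}(a), we may apply \eqref{eq:budget} for $E$ to the sums over children. So fix one parent $y_0$, let $\cN$ be its set of children, and put $\bar\mu_i=\mu_i(y_0)$.

By \eqref{eq:slow} for $E$ and the last bound in \eqref{eq:generic}, we have $\mu_i\sim\bar\mu_i$ on $B_E(y_0,C)$. Hence $|\det E(y_0)|/|\det G(z)|\sim\prod_i(\bar\mu_i/h)^{1/2}$ for $z\in\cN$, and it suffices to show that
\begin{equation}\label{eq:local}
\Big\|\sum_{z\in\cN}f_z\Big\|_p\lessapprox\prod_i(\bar\mu_i/h)^{\alpha/2}\Big(\sum_{z\in\cN}\|f_z\|_p^p\Big)^{1/p}.
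\end{equation}

Choose scales $\max_i\bar\mu_i=\sigma_0>\sigma_1>\dots>\sigma_J=h$ that include every $\bar\mu_i$ and have ratios $\tau_j=\sigma_{j+1}/\sigma_j\ge1/K$. By \eqref{eq:range} we can take $J\lesssim1$. Let $\cN_J=\cN$, let $\cN_j$ be a maximal $G^{\sigma_j}$-separated subset of $\cN_{j+1}$, and assign parents. Then $\#\cN_0\lesssim1$, because $G^{\sigma_0}\sim E$ on $\cN$.

For $y\in\cN_j$, let $f^j_y$ be the sum of $f_z$ over the descendants $z\in\cN$ of $y$. By \eqref{eq:parent}, it has Fourier support in $N^a_{rh}(B_{G^{\sigma_j}}(y,Cr))$. Let $I_j=\{i:\bar\mu_i\ge\sigma_j\}$. We claim that
\begin{equation}\label{eq:step}
\|f^j_y\|_p\lesssim\tau_j^{-\eps-\alpha\#I_j/2}\Big(\sum_{z\text{ child of }y}\|f^{j+1}_z\|_p^p\Big)^{1/p}.
\end{equation}
Iterating \eqref{eq:step} proves \eqref{eq:local}, since
\[
\prod_j\tau_j^{-\eps}=(\sigma_0/h)^\eps\lesssim K,\qquad\prod_j\tau_j^{-\#I_j}=\prod_i\bar\mu_i/h .
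\]

To prove the claim, write $\sigma,\tau,I$ for $\sigma_j,\tau_j,I_j$. Note that $\bar\mu_i\le\tau\sigma$ for $i\notin I$. Change the frequency variables $(x,t)$ to $(u,s)$ by
\[
x=y+G^\sigma(y)u,\qquad t=a(y)+\nabla a(y)(x-y)+\sigma s .
\]
For a child $z$ we have $G^{\tau\sigma}(z)=G^\sigma(z)D$, where $D$ is diagonal, $D_{ii}\sim\tau^{1/2}$ for $i\in I$, and $D_{ii}\sim1$ otherwise. By Lemma \ref{lem:key},
\[
G^\sigma(y)^{-1}G^{\tau\sigma}(z)=(\Id+O(K^{-1}))D=D(\Id+O(K^{-1/2})).
\]
So in the $u$ variables, the ellipsoid of $z$ is comparable to a box with sides $\tau^{1/2}$ in the directions $i\in I$ and $1$ in the others. These ellipsoids are disjoint and lie in $|u|\lesssim1$. Hence the projections of their centres to $\R^I$ have $O(1)$ points in each ball of radius $\tau^{1/2}$. If $\sigma\le Ch$, then $\tau\sim1$ and there are $O(1)$ children, so \eqref{eq:step} is trivial.

Suppose that $\sigma>Ch$ with $C$ large. By Lemma \ref{lem:key} and Taylor's theorem, the graph of $a$ over $|u|\lesssim1$ is
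\[
s=\sum_ic_iu_i^2+O(K^{-2}),\qquad c_i=\frac{\lambda_i(y)}{2(\sigma+|\lambda_i(y)|)}.
\]
Here $|c_i|\sim1$ for $i\in I$, and $|c_i|\lesssim\tau$ otherwise. Since $K^{-2}$ and $h/\sigma$ are at most $\tau$, each $f^{j+1}_z$ has Fourier support in $|s-\sum_{i\in I}c_iu_i^2|\lesssim\tau$. Theorem \ref{thm:BD}, in the variables $(u_i)_{i\in I}$ and $s$, now gives \eqref{eq:step} for $p\le p_{\#I}$. This covers both ranges in (ii), because $\#I\le\operatorname{rank}D^2a(y)$. \qed

\section{Decoupling most of a semialgebraic set}\label{sec:most}

\begin{prop}\label{prop:most}
Let $X\sub[-2,2]^n$ be semialgebraic, with
\[
|X|\le V,\qquad|\pi_jX|\le V/\eta\quad(1\le j\le n).
\]
Then there are $O(1)$ fields, inscribed in $X$ and with budget $V$ for $2\le p\le p_{n-1}$, whose domains cover $X$ up to a set of measure $\lesssim V/K$.
\end{prop}

\begin{proof}
We induct on $n$, for all small $\eps$ at once.

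Let $n=1$ and $X\neq\varnothing$, so that $\eta\le V$. Then $X$ consists of $O(1)$ points and intervals. On each interval $I$ with $|I|\ge\eta/K$, take the constant field $|I|/K^2$, omitting the points within $|I|/K$ of an endpoint. Separated sets have $\lesssim K^2$ points, so \eqref{eq:budget} follows from the triangle inequality. Now let $n\ge2$.

\smallskip\noindent\underline{Step 1: Bands.}
By (A1)--(A3), $X$ contains, and up to a null set equals, a union of $O(1)$ bands
\[
\{(x,t):x\in\Omega_0,\ |t-a(x)|<w(x)\},
\]
where $\Omega_0\sub\R^{n-1}$ is open, $a$ is $C^3$ and $w>0$. The part where $w<\eta/K$ has measure $\lesssim|\pi_nX|\eta/K\le V/K$, and we discard it. The rest splits into $O(1)$ bands over sets $\Omega=\{h/K\le w<h\}$, where $h\in\{\eta,K\eta,K^2\eta,\dots\}$. Fix one of them and put $V'=KV/h$. Fubini's theorem gives
\[
|\Omega|\le V',\qquad|\pi_j\Omega|\le K|\pi_jX|/h\le V'/\eta\quad(j<n).
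\]
The graph of $a$ lies in $X$. So Lemma \ref{lem:semi}(a), applied along lines parallel to $e_j$, gives $\int_{\Omega_0}|\partial a/\partial x_j|\lesssim|\pi_jX|\le V/\eta$. Therefore $|\nabla a|\le K^2h/\eta$ outside a set of measure $\lesssim V'/K^2$.

\smallskip\noindent\underline{Step 2: The base.}
Apply the induction hypothesis to $\Omega$ and $V'$, restrict the resulting fields to the set where $|\nabla a|\le K^2h/\eta$, and apply Proposition \ref{prop:graph} to each. In both results use $K^2$ in place of $K$. We obtain $O(1)$ fields $G$, inscribed in $\Omega$, that satisfy (i) and (ii) with $V'$ for $2\le p\le p_{n-1}$. Their domains $Y'$ cover $\Omega$ up to measure $\lesssim V'/K^2$. The part of the band above the uncovered set has measure $\lesssim hV'/K^2=V/K$.

\smallskip\noindent\underline{Step 3: Lifting.}
On the part of the band above one $Y'$, define
\[
\tilde G(y,t)=\begin{pmatrix}G(y)&0\\\nabla a(y)G(y)&h\end{pmatrix},\qquad\text{so that}\qquad
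\tilde G^{-1}=\begin{pmatrix}G^{-1}&0\\-\nabla a/h&1/h\end{pmatrix}.
\]
Thus $\|\tilde G^{-1}\|\lessapprox\eta^{-1}$. By (i), for $x\in B_G(y,r)$ we have
\begin{equation}\label{eq:flat}
|(\nabla a(x)-\nabla a(y))G(y)|\lesssim h,\qquad|a(x)-a(y)-\nabla a(y)(x-y)|\lesssim h .
\end{equation}
The first bound, with \eqref{eq:slow} for $G$, gives \eqref{eq:slow} for $\tilde G$. So $\tilde G$ is a field. The second bound gives
\[
B_{\tilde G}((y,t),r)\sub N^a_{Ch}(B_G(y,r)),
\]
and these two sets have comparable volumes.

Given a $\tilde G$-separated set, choose parents for its projection to $Y'$ with respect to $G$. By comparing volumes, each parent receives $O(1)$ points. Since $V'/|\det G|=KV/|\det\tilde G|$, (ii) shows that $\tilde G$ has budget $V$.

Finally, by Lemma \ref{lem:field}(a), $A=K^{-4}\tilde G$ is a field with budget $V$. Restrict it to the points $z$ with $B_A(z,K)=B_{\tilde G}(z,K^{-3})\sub X$. The ellipsoids $B_{\tilde G}(z,1)$ lie in $N^a_{Ch}(\Omega)$, which has measure $\lesssim KV$. So by Lemma \ref{lem:field}(b) this restriction loses measure $\lesssim V/K^2$.
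\end{proof}

\section{Decoupling all of a semialgebraic set}\label{sec:all}

Here we prove Theorem \ref{thm:semi}. Write $Q=(-1,1)^n$.

\begin{lem}\label{lem:round}
In the setting of Theorem \ref{thm:semi}, there is a semialgebraic set $X'\sub X$ with
\begin{equation}\label{eq:gain}
|X'+\eta Q|\lesssim K^{-1}|X+\eta Q|
\end{equation}
such that $X\setminus X'$ has a cover as in that theorem, but with width $\gtrapprox\eta$ and cost $\lessapprox1$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:semi} assuming Lemma \ref{lem:round}]
Apply the lemma to $X$, then to $X'$, and so on, $\lceil n/\eps\rceil+1$ times. The number of rounds is bounded, so the complexities remain bounded. The last remainder $X''$ satisfies $|X''+\eta Q|\lesssim\delta^{n+\eps}$. For small $\delta$ this is less than $\eta^n$, so $X''$ is empty. Take the union of the covers. The exponent $C_n$ depends only on $n$, so running the argument with $\eps/(C_n+1)$ in place of $\eps$ gives the stated width and cost.

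We assumed that $\delta$ is small. Otherwise, use the cubes $x+[-\eta,\eta]^n$ with $x$ in a maximal $\eta$-separated subset of $X$; there are $O(1)$ of them. Likewise, if $\delta$ is not small in terms of $r$, then our cover has $O_r(1)$ members and the assertions about $r$-dilates are trivial.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:round}]
Let $X^+=X+\eta Q$ and $V=|X^+|$. A line parallel to $e_j$ that meets $X^+$ does so in length at least $2\eta$, so $|\pi_jX^+|\le V/\eta$. Propositions \ref{prop:most} and \ref{prop:graph} give $O(1)$ fields $G$, inscribed in $X^+$ and satisfying (i) and (ii) in the required range of $p$, whose domains cover $X^+$ up to measure $\lesssim V/K$.

\smallskip\noindent\underline{Step 1: From volume to cardinality.}
Since $\delta^C\lesssim|\det G|\lesssim1$, we can split each domain into $O(1)$ sets $Y$ on which $|\det G|$ varies by a factor of at most $K$. Discard those with $|Y|<V/K$, and let $Y^*$ be the union of the others. Then $|X^+\setminus Y^*|\lesssim V/K$.

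In each remaining $Y$ take a maximal $G$-separated set $\cN$. By \eqref{eq:parent}, the parallelograms
\[
R_y=y+CG(y)[-1,1]^n\sub X^+,\qquad y\in\cN,
\]
form a boundedly overlapping cover of $Y$, and they have width $\gtrapprox\eta$. For each $y\in\cN$,
\[
V/K\le|Y|\lesssim K\,|\det G(y)|\,\#\cN .
\]
So the weights $V/|\det G(y)|$ in \eqref{eq:budget} are $\lessapprox\#\cN$. By (ii) and the consequence \eqref{eq:flat} of (i), the family $\{R_y\}$ decouples the graph of $a$ at scale $h$ at cost $\lessapprox1$.

\smallskip\noindent\underline{Step 2: Translation.}
The set $Y^*$ fills most of $X^+$, but it might miss $X$. Let $\Lambda=(\eta/M)\mathbb Z^n\cap\eta Q$, where $M$ is a large integer, and put
\[
X'=\{x\in X:(x+\Lambda)\cap Y^*=\varnothing\}.
\]
If $x\in X'$, then every point of $x+\eta Q$ is within $\eta/M$, in each coordinate, of a point outside $Y^*$. By Lemma \ref{lem:semi}(b) we can fix $M\lesssim1$ so that $Y^*$ then occupies at most half of $x+\eta Q$. Take a maximal disjoint family of such cubes. Their triples cover $X'+\eta Q$, so $|X'+\eta Q|\lesssim|X^+\setminus Y^*|$. This is \eqref{eq:gain}.

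The set $X\setminus X'$ is covered by the $O(1)$ translated families $\{R_y-v\}$, $v\in\Lambda$, which lie in $X^*$. Since $|\nabla a|\le h/\eta$, translation by $v$ changes $a$ by $O(h)$. So each translated family still decouples the graph of $a$ at scale $h$.
\end{proof}

\section{Decoupling for polynomials and smooth functions}\label{sec:poly}

We now prove Theorem \ref{thm:main}. We may take $\eps<1/10$. We may also take $\delta$ small in terms of $n,d,\eps$, since otherwise cubes of side $2\delta$ will do. Put
\[
L=\delta^{-\eps},\qquad\eta=L\delta,
\]
and partition $[-1,1]^n$ into cubes $T$ of side $\sim L^{-2}$, which is much larger than $\eta$. It suffices to treat each $T$ separately, using parallelograms contained in $CT$. Indeed, the union of the resulting covers is boundedly overlapping, and the extra cost $O(L^{2n})$ is absorbed by renaming $\eps$. Note that $\|\phi\|_{C^2([-2,2]^n)}\lesssim1$, and that Theorem \ref{thm:semi} will give width at least $\delta^\eps\eta=\delta$.

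\subsection{Graphs}
Let $h=c\delta$, and let $a$ be $\phi$ minus its first order Taylor polynomial at the centre of $T$. On $3T$ we have $|\nabla a|\lesssim L^{-2}$, so $|\nabla a|\le h/\eta$ for small $\delta$. Apply Theorem \ref{thm:semi} with $X=T$. After a shear, the resulting cover decouples the graph of $\phi$ at scale $\delta$.

On each of its members $R$, the polynomial $\phi$ is within $O(h)$ of an affine function. Rescale $R$ to a cube and use the equivalence of norms on polynomials of degree at most $d$. This shows that $R$ is $(\phi,O(h))$-flat, with a constant independent of $c$. Choosing $c$ small proves $U(n)$. If $\det D^2\phi\equiv0$, then $\det D^2a\equiv0$, and we get the larger range of $p$.

\subsection{Sublevel sets}
Let $X=\{x\in T:|\phi(x)|\le\delta\}$. If $X$ is nonempty, pick $x_0\in X$ and put $\sigma=|\nabla\phi(x_0)|$.

\smallskip\noindent\fbox{Case $\sigma\le1/L$}
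Here $|\nabla\phi|\lesssim1/L$ on $3T$, so $|\phi|\lesssim\delta$ on $X^*$. Apply Theorem \ref{thm:semi} with $a=0$ and $h=1$. The parallelograms $R\times[-1,1]$ decouple for $2\le p\le p_{n-1}$. Testing on functions $f_R(x)g(t)$ shows that the $R$ do too.

\smallskip\noindent\fbox{Case $\sigma>1/L$}
After a rigid motion, $x_0=0$ and $\nabla\phi(0)=\sigma e_n$. On $CT$ we have $|\nabla\phi-\sigma e_n|\lesssim L^{-2}\ll\sigma$. So the level set $\{\phi=\phi(0)\}$ is there the graph $x_n=a(x')$ of a smooth semialgebraic function on a ball containing $\pi_n(3T)$, with $|\nabla a|\lesssim L^{-2}/\sigma$. Put $h=\delta/\sigma$. Then
\[
\delta\lesssim h\le\eta,\qquad|\nabla a|\le h/\eta,\qquad X\sub N^a_{4h}(\pi_nX).
\]
Apply Theorem \ref{thm:semi} in dimension $n-1$ to $\pi_nX$ and $a$. The parallelograms $N^{\ell_R}_{Ch}(R)$ cover $X$, are boundedly overlapping, and decouple for $2\le p\le p_{n-1}$. On them $|\phi|\lesssim\delta+\sigma h\lesssim\delta$. Since $|\nabla a|\le1$, the function $\ell_R$ varies by $O(h)$ on the ball of radius $\delta$ about the centre of $R$. So they have width at least $\delta$ when $C$ is large. (For $n=1$, take the single interval $[-Ch,Ch]$.)

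This proves $S(n)$ and completes the proof of Theorem \ref{thm:main}. \qed

\subsection{Smooth functions}
To prove Corollary \ref{cor:smooth}, replace $\phi$ on each $T$ by its Taylor polynomial $P$ of degree $\lceil1/\eps\rceil+1$ at the centre of $T$. Then $|\phi-P|+|\nabla\phi-\nabla P|\lesssim\delta^2$ on $CT$. The two arguments above use only the degree of the polynomial and its $C^2$ norm on $CT$. Run them for $P$, asking for $(P,\delta/2)$-flatness in the first and taking $X=\{x\in T:|P(x)|\le2\delta\}$ in the second. The resulting covers have the required properties for $\phi$. \qed

\end{document}
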